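# The KPZ equation from gradient exclusion processes with arbitrary continuous initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weakly asymmetric, finite-range, speed-change exclusion processes of gradient type on the circle converge to the KPZ equation from every sequence of initial configurations whose rescaled heights converge uniformly. We assume no entropy bound, Hölder bound, duality or comparison principle. The proof rests on a heat-kernel bound in configuration space that is uniform in the system size, and on an approximate maximum principle for the height function.

## 1. Introduction

### The model

Let $\mathbb T_N=\mathbb Z/N\mathbb Z$ and $\mathbb T=\mathbb R/\mathbb Z$. Let $\Omega_N$ be the set of $\eta\in\{0,1\}^{\mathbb T_N}$ with $\rho_NN$ particles, where $\rho_N\to\rho\in(0,1)$, and let $\mu$ be the uniform measure on $\Omega_N$. Write $\tau_x$ for the shift and $\eta^{x,y}$ for $\eta$ with sites $x,y$ exchanged. For a local function $g$, let $\hat g(\sigma)$ be its mean under the Bernoulli product measure $\nu_\sigma$.

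Given local functions $r_k,a_k$, $1\le k\le R$, consider the generator
$$\mathcal Lf(\eta)=\sum_{x\in\mathbb T_N}\sum_{k=1}^R\tau_x\big(N^2r_k+N^{3/2}a_k\big)(\eta)\,\big[f(\eta^{x,x+k})-f(\eta)\big].$$
Put
$$a_+=\sum_k\sum_{x\le0<x+k}\eta_x(1-\eta_{x+k})\,\tau_xa_k,\qquad a_-=\sum_k\sum_{x\le0<x+k}\eta_{x+k}(1-\eta_x)\,\tau_xa_k,$$
and define $r_\pm$ in the same way. We assume:

- **(A1)** Each $r_k$ is nonnegative and independent of $\eta_0,\eta_k$. Also $r_1>0$, and the total rates are nonnegative for large $N$.
- **(A2)** $r_+-r_-=\omega-\tau_1\omega$ for a local function $\omega$.
- **(A3)** $\sum_k[a_k(\eta^{0,k})-a_k(\eta)]=\omega'-\tau_1\omega'$ for a local function $\omega'$.

Condition (A2) is the gradient condition. Condition (A3) makes $\mu$ and the Bernoulli measures invariant. The current and diffusivity are
$$J(\sigma)=\hat a_+(\sigma)-\hat a_-(\sigma),\qquad D(\sigma)=\sum_kk^2\hat r_k(\sigma)>0 .$$

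The height $h_t:\mathbb T_N\to\mathbb R$ satisfies $h_t(x)-h_t(x-1)=N^{-1/2}(\eta_x(t)-\rho_N)$. The value $h_t(x)$ decreases by $N^{-1/2}$ when a particle crosses the bond $(x,x+1)$ to the right, and increases by $N^{-1/2}$ when one crosses to the left. Interpolate linearly and set
$$H^N_t(y)=h_t(Ny+v_Nt)+NJ(\rho_N)t,\qquad v_N=N^{3/2}J'(\rho_N),\quad y\in\mathbb T .$$

### Results

**Theorem 1.** Assume (A1)–(A3) and $J''(\rho)\ne0$. Put $\chi=\rho(1-\rho)$, $D_0=D(\rho)$ and $\lambda_0=-J''(\rho)/(2D_0)$. Suppose the initial heights are deterministic and $H^N_0\to H_0$ uniformly. Then, for every $T$, $H^N$ converges in law in the Skorokhod space $\mathbb D([0,T];C(\mathbb T))$ to
$$\lambda_0^{-1}\log\mathcal Z_t+\tfrac1{12}D_0\chi^2\lambda_0^3\,t .$$
Here, with $\xi$ a space-time white noise, $\mathcal Z$ is the Itô solution of
$$\partial_t\mathcal Z=D_0\,\partial_y^2\mathcal Z+\lambda_0\sqrt{2\chi D_0}\,\mathcal Z\xi,\qquad \mathcal Z_0=e^{\lambda_0H_0}.\tag{1}$$

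Up to the stated drift, the limit is the Cole–Hopf solution of
$$\partial_tH=D_0\partial_y^2H-\tfrac12J''(\rho)(\partial_yH)^2+\sqrt{2\chi D_0}\,\xi .$$
The drift agrees with the one found at stationarity in [GP]. Random initial data converging in law in $C(\mathbb T)$ are covered by conditioning.

Theorem 1 follows from two estimates. Let $T_M=\inf\{t:\max h_t-\min h_t>M\}$.

**Theorem 2 (smoothing).** There is a constant $C$ such that, for all large $N$, all $M\ge1$, $0<t\le1$ and $\eta,\eta'\in\Omega_N$,
$$P_\eta\big(\eta(t)=\eta',\ T_M>t\big)\le e^{CM^2/t}\mu(\eta').$$

**Theorem 3 (approximate maximum principle).** Let $\kappa=1/200$. There is $t_0>0$ such that the following holds for $0<t\le t_0$ and $N\ge N_0(t)$. If $\phi\in C^2(\mathbb T)$, $\|\phi'\|_\infty,\|\phi''\|_\infty\le t^{-\kappa}$ and $\|H_0^N-\phi\|_\infty\le1$, then with probability at least $1-t^2$,
$$\sup_{s\le t}\|H^N_s-\phi\|_\infty\le\|H^N_0-\phi\|_\infty+t^{\kappa/2}.$$

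### Previous results and what is new

Bertini and Giacomin [BG] derived the KPZ equation from simple exclusion. Dembo and Tsai [DT] and Yang [Y2] treated classes of longer jumps whose rates do not depend on the surrounding configuration. For configuration-dependent rates, the best results I know are the following.

- Gonçalves and Jara [GJ] and Gonçalves, Jara and Sethuraman [GJS], together with the uniqueness theorem of Gubinelli and Perkowski [GP], cover gradient models started at equilibrium or with bounded relative entropy. A deterministic configuration has entropy of order $N$.
- Yang [Y3] reaches general continuous data for models whose heights obey a comparison principle.
- Yang [Y4, Y5] treats Hölder data for simple exclusion perturbed by a configuration-dependent drift of order $N$, rather than $N^{3/2}$. The paper [Y5] needs no explicit invariant measure.
- For Ginzburg–Landau diffusions, Yang [Y6, Y7] allows initial laws whose entropy or density is bounded by a small power of $N$.

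Theorem 1 removes the near-equilibrium assumption, on the circle, for the speed-change models of [GJ] and their finite-range versions. To my knowledge it is new even for
$$r_1=1+\alpha(\eta_{-1}+\eta_2),\qquad a_1=r_1\eta_0(1-\eta_1),\qquad\alpha>0,$$
started from the alternating configuration. This model has a nonlinear diffusivity and no comparison principle for heights. We do not treat the whole line, wedge data or non-gradient models.

### Method

The starting point is the *local hydrodynamics* idea of Yang's slow-bond paper [Y1]. There, a local function at a single site, multiplied by the Gärtner transform, is replaced by a function of the density in the adjacent block using a logarithmic Sobolev inequality. That density is then read as a height increment, and a stopping-time argument closes the estimate.

We use these three steps to obtain a priori bounds. Reading block densities as height increments gives Theorem 2. A one-sided single-site replacement shows that $e^{\lambda h}$ is almost a subsolution for all large $|\lambda|$. Thus bounded height keeps the law close to equilibrium, and closeness to equilibrium keeps the height bounded.

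## 2. Standard tools

Throughout, $N$ is large. Constants $c,C>0$ do not depend on $N$ or on the parameter $\lambda$ introduced below. For $u:\Omega_N\to\mathbb R$ and an interval $B$, put
$$\mathcal D_j(u)=\mu\big[(u(\eta^{j,j+1})-u(\eta))^2\big],\qquad\mathcal D_B=\sum_{j,j+1\in B}\mathcal D_j,\qquad I(u)=N^2\sum_j\mathcal D_j(u).$$
By invariance and (A1), $-\mu[u\mathcal Lu]\ge c_*I(u)$ for some $c_*\in(0,1]$. Let $\mu_B$ denote averaging over permutations of the sites of $B$. Let $P_\mu$ be the law of the process with $\eta(0)\sim\mu$ and $h_0(0)=0$.

**Logarithmic Sobolev inequality** [LY, Yau]. Uniformly in the number of particles,
$$\mu[\operatorname{Ent}_{\mu_B}(u^2)]\le C|B|^2\mathcal D_B(u).\tag{2}$$
The Poincaré inequality holds with a constant of the same order. By the entropy inequality, for any function $X$,
$$\mu[u^2X]\le C|B|^2\mathcal D_B(u)+\mu[u^2\log\mu_Be^X].\tag{3}$$

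**Sampling without replacement** [H, S]. Let $S_i$ be the number of particles in the first $i$ sites of $B$, minus its $\mu_B$-mean. Then
$$\mu_Be^{sS_i}\le e^{is^2/8},\qquad\mu_B\big(\max_i|S_i|\ge s\big)\le4e^{-cs^2/|B|}.\tag{4}$$
The second bound follows from the first by Doob's inequality for the martingale $S_i/(|B|-i)$, $i\le|B|/2$, and reflection.

**Equivalence of ensembles.** Let $g$ be a function of $\eta_1,\dots,\eta_{\ell_0}$. For $\ell\ge\ell_0$ put $\sigma_\ell=\ell^{-1}\sum_{i=1}^\ell\eta_i$ and $g_\ell=\mu_{[1,\ell]}g$. A product of $n$ distinct occupation variables has conditional mean $\prod_{i=0}^{n-1}(\ell\sigma_\ell-i)/(\ell-i)$. Hence
$$g_\ell=\hat g(\sigma_\ell)-\frac{\sigma_\ell(1-\sigma_\ell)}{2\ell}\hat g''(\sigma_\ell)+O(\|g\|_\infty\ell^{-2}).\tag{5}$$

**Additive functionals.** Consider a stationary finite Markov chain with generator $\mathcal L$ and law $\mu$, and bounded time-dependent functions $U_s$. The Feynman–Kac bound [KL, Appendix 1.7] is
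$$\log E\,e^{\int_0^tU_s\,ds}\le\int_0^t\sup_{\mu[u^2]=1}\big\{\mu[u^2U_s]+\mu[u\mathcal Lu]\big\}\,ds.\tag{6}$$
If $\mu[U_su]\le K(-\mu[u\mathcal Lu])^{1/2}$ for all $s$ and $u$, the Kipnis–Varadhan bound [CLO, Lemma 4.3] gives, with a universal $C$,
$$E\sup_{t\le T}\Big(\int_0^tU_s\,ds\Big)^2\le CTK^2.\tag{7}$$
Neither bound requires reversibility.

## 3. Proof of Theorem 2

Let $\Omega^M=\{\eta:\max h-\min h\le M\}$. The next lemma is a discrete analogue of the HWI inequality [OV].

**Lemma 4.** If $u$ vanishes outside $\Omega^M$, $M\ge1$ and $0<a\le1$, then
$$\operatorname{Ent}_\mu(u^2)\le aI(u)+CM^2a^{-1}\mu[u^2].$$

*Proof.* Normalize so that $\pi=u^2\mu$ is a probability measure. It suffices to prove, for every integer $n\ge2$,
$$\operatorname{Ent}_\mu(u^2)\le Cn^{-2}I(u)+Cn^2M^2.\tag{8}$$
For $n>N$ this holds because the entropy is at most $N\log2$.

For $n\le N$, split $\mathbb T_N$ into consecutive intervals $B_1,\dots,B_n$ with lengths in $[\ell/2,2\ell]$, where $\ell=N/n$. Let $k_i$ be the number of particles in $B_i$. Put $Y_i=k_1+\dots+k_i$ and $Y=(Y_1,\dots,Y_{n-1})$. Given $Y$, the measure $\mu$ is a product over blocks. The chain rule, tensorization and (2) give
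$$\operatorname{Ent}_\mu(u^2)\le Cn^{-2}I(u)+\pi[\log\pi(Y)]-\pi[\log\mu(Y)].$$

Let $\mathcal F_i$ be generated by the configuration outside $B_i\cup B_{i+1}$. It determines $Y_1,\dots,Y_{i-1}$, and conditioning reduces Shannon entropy. Therefore
$$\pi[\log\pi(Y)]\le\sum_{i<n}\pi[\log\pi(Y_i|\mathcal F_i)]\le\sum_{i<n}\pi[\log\mu(Y_i|\mathcal F_i)]+Cn^{-2}I(u).$$
The second inequality uses data processing and (2) on $B_i\cup B_{i+1}$.

By Stirling's formula, the Binomial$(m,\rho_N)$ weights satisfy
$$cm^{-1/2}e^{-C(k-m\rho_N)^2/m}\le p_m(k)\le Cm^{-1/2},\qquad0\le k\le m.$$
On $\Omega^M$, the number of particles in any interval $B$ is within $M\sqrt N$ of $\rho_N|B|$. So on $\Omega^M$,
$$\mu(Y_i|\mathcal F_i)=\frac{p_{|B_i|}(k_i)\,p_{|B_{i+1}|}(k_{i+1})}{p_{|B_i|+|B_{i+1}|}(k_i+k_{i+1})}\le\ell^{-1/2}e^{CnM^2},$$
$$\mu(Y)=\frac{\prod_ip_{|B_i|}(k_i)}{p_N(\rho_NN)}\ge\ell^{-(n-1)/2}e^{-Cn^2M^2}.$$
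The powers of $\ell$ cancel, which proves (8). ∎

We now apply the Davies–Simon argument [DS]. Let $P^M_s$ be the semigroup killed on leaving $\Omega^M$, and let $f_s=P^M_sf$ with $f\ge0$. For $p\ge2$, convexity of $x^{p/2}$ gives
$$\mu[f_s^{p-1}\mathcal Lf_s]\le\frac2p\,\mu[f_s^{p/2}\mathcal Lf_s^{p/2}]\le-\frac{2c_*}pI(f_s^{p/2}).$$
Take $p(s)=2(1-s/t)^{-2}$ and apply Lemma 4 with $a=2c_*p/p'=c_*(t-s)$. Then
$$\frac d{ds}\log\|f_s\|_{p(s)}\le\frac1{\mu[f_s^p]}\Big(\frac{p'}{p^2}\operatorname{Ent}_\mu(f_s^p)-\frac{2c_*}pI(f_s^{p/2})\Big)\le\frac{CM^2}{t^2}.$$
Thus $\|P^M_t\|_{2\to\infty}\le e^{CM^2/t}$. The time-reversed chain has the same Dirichlet form, so duality gives the same bound for $\|P^M_t\|_{1\to2}$. Composing the two bounds at time $t/2$ proves Theorem 2. ∎

## 4. A single-site estimate

Fix $\ell_0$ and $K$. Call a function $g$ of $\eta_1,\dots,\eta_{\ell_0}$ *admissible* if $|g|\le K$ and, for some $\sigma_*\in[K^{-1},1-K^{-1}]$,
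$$\hat g(\sigma)\le-K^{-1}(\sigma-\sigma_*)^2\quad\text{on }[0,1].$$

**Lemma 5.** There is $C=C(\ell_0,K)$ such that, for admissible $g$, real $0<L\le N$ and all $u$,
$$\mu[u^2g]\le\frac CL\mu[u^2]+CL^{3/2}\sum_{1\le j<L}j^{-1/2}\mathcal D_j(u).$$

*Proof.* We first show that
$$\hat g'(\sigma)^2\le-C\hat g(\sigma)\quad\text{on }[0,1].\tag{9}$$
Within distance $1/(2K)$ of the endpoints, $-\hat g$ is bounded below, so (9) holds there. Elsewhere use $0\ge\hat g(\sigma+s)\ge\hat g(\sigma)+s\hat g'(\sigma)-Cs^2$, with $s$ a small fixed multiple of $\hat g'(\sigma)$.

The lemma is trivial for $L<2\ell_0$. Otherwise we may assume $L=2^n\ell_0$, after decreasing $L$ by a factor of at most 2. We double the block size repeatedly, as in [GJ].

Let $B=[1,2\ell]$ and $\Xi=\sqrt\ell(\sigma_\ell-\sigma_{2\ell})$. By (5) and Taylor's formula,
$$\ell(g_\ell-g_{2\ell})=\sqrt\ell\,\hat g'(\sigma_{2\ell})\,\Xi+Y,\qquad|Y|\le C(1+\Xi^2).$$
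The left side and $\Xi$ are centered under $\mu_B$, so $Y$ is too. By (4), $\Xi$ is uniformly sub-Gaussian and $Y$ is uniformly sub-exponential. By Cauchy–Schwarz, for $0<\vartheta\le\vartheta_0$ with $\vartheta_0$ a small constant,
$$\log\mu_Be^{\vartheta\ell(g_\ell-g_{2\ell})}\le C\vartheta^2\big(\ell\hat g'(\sigma_{2\ell})^2+1\big)\le\vartheta^2(-C_1\ell g_{2\ell}+C).$$
The last step uses (9) and (5). Inequality (3) now gives
$$\mu[u^2g_\ell]\le(1-C_1\vartheta)\mu[u^2g_{2\ell}]+\frac{C\vartheta}\ell\mu[u^2]+\frac{C\ell}\vartheta\mathcal D_{[1,2\ell]}(u).$$

Assume $C_1\vartheta_0\le1$, take $\vartheta=\vartheta_0(\ell/L)^{3/2}$, and put $A_\ell=\max(\mu[u^2g_\ell],0)$. Then
$$A_\ell\le A_{2\ell}+C\ell^{1/2}L^{-3/2}\mu[u^2]+CL^{3/2}\ell^{-1/2}\mathcal D_{[1,2\ell]}(u).$$
Similarly, (3) with the bounded centered function $X=L^{-3/2}(g-g_{\ell_0})$ gives
$$\mu[u^2g]\le A_{\ell_0}+CL^{-3/2}\mu[u^2]+CL^{3/2}\mathcal D_{[1,\ell_0]}(u).$$
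Finally, $A_L\le CL^{-1}\mu[u^2]$ by (5) and $\hat g\le0$. Summing over $\ell=\ell_0,2\ell_0,\dots,L/2$ completes the proof. ∎

## 5. The Gärtner transform with a free parameter

Let $\min(1,|\lambda_0|)\le|\lambda|\le N^{1/4}$ and $\theta=\lambda N^{-1/2}$. Define
$$Z_x=e^{\lambda(h_t(x)+NJ(\rho_N)t)},\qquad\zeta_x=e^{\theta(\eta_x-\rho_N)},$$
so that $Z_{x+1}=Z_x\zeta_{x+1}$. Put $\sigma^\beta=\sigma e^\beta/(1-\sigma+\sigma e^\beta)$. The function $z(\sigma)=\nu_\sigma(\zeta_1)$ is affine with slope $z'=\theta+O(\theta^2)$, and
$$\log z(\sigma)=\int_0^\theta(\sigma^\beta-\rho_N)\,d\beta.\tag{10}$$
Let $\sigma_*=\rho_N+O(\theta)$ be the solution of $z(\sigma_*)=1$.

For $\varphi\in C^2(\mathbb T)$ write
$$\varphi_x=\varphi\Big(\frac{x-v_Nt}N\Big),\qquad\varphi^\nabla_x=N(\varphi_x-\varphi_{x-1}),\qquad X_t(\varphi)=\frac1N\sum_x\varphi_xZ_x .$$
We also write $\mathcal L$ for the generator of the height process.

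**Lemma 6.** There are a fixed integer $n_0$, numbers $\Gamma,V$, and uniformly bounded functions $b,q$ of $\eta_1,\dots,\eta_{2n_0}$ such that
$$(\partial_t+\mathcal L)X_t(\varphi)=\frac1N\sum_xZ_x\Big[\Gamma\varphi_x+\frac{V\varphi^\nabla_x-v_N\varphi'_x}N\Big]+\sum_xZ_x\big[\lambda^2\varphi_{x+n_0}\tau_xq-\theta\varphi^\nabla_{x+n_0}\tau_xb\big].\tag{11}$$
With $\chi_N=\rho_N(1-\rho_N)$, they satisfy:

1. $\Gamma=-\lambda^3\big(J''(\rho_N)\chi_N^2/24+O(\theta)\big)$ and $V=v_N+O(\lambda^2N^{1/2})$.
2. $\hat b(\sigma_*)=0$ and $\hat b'(\sigma_*)=D(\rho_N)+O(\theta)$.
3. $\hat q(\sigma)=-(\sigma-\sigma_*)^2\big(\Psi_\lambda(\sigma)+O(\theta)\big)$ on $[0,1]$, where
$$\Psi_\lambda(\sigma)=\int_0^1\Big[D+\frac{1-s}\lambda J''\Big]\big(\rho_N+s(\sigma-\rho_N)\big)\,ds .$$

*Proof.* Let $m_a=(e^{-\theta}-1)a_++(e^\theta-1)a_-$, and define $m_r$ likewise. Then $(\partial_t+\mathcal L)Z_x=Z_x\tau_xm$, where
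$$m=N^2m_r+N^{3/2}\big(m_a+\theta J(\rho_N)\big).$$
Let $\langle\cdot\rangle_\sigma$ denote the mean under the product measure with density $\sigma^\theta$ on sites $\le0$ and density $\sigma$ on sites $\ge1$.

*Step 1: an exact formula.* Let $G(\alpha,\beta)$ be the mean of $(e^{\beta-\alpha}-1)a_++(e^{\alpha-\beta}-1)a_-$ under the product measure with density $\sigma^\alpha$ on sites $\le0$ and $\sigma^\beta$ on sites $\ge1$. By (A3), the operator $Af=\sum_{x\in\mathbb Z}\sum_k\tau_xa_k\,[f(\eta^{x,x+k})-f(\eta)]$ satisfies $\nu_{\sigma^\alpha}(Af)=0$ for every local $f$.

Take for $f$ the Radon–Nikodym derivative that changes the density to $\sigma^\beta$ and $\sigma^\gamma$ on two long adjacent intervals. Only jumps across the three interfaces change $f$, so
$$G(\alpha,\beta)+G(\beta,\gamma)+G(\gamma,\alpha)=0.$$
Also $G(\alpha,\alpha)=0$ and $\partial_\beta G(\alpha,\beta)|_{\beta=\alpha}=J(\sigma^\alpha)$. Hence $G(\alpha,\beta)=\int_\alpha^\beta J(\sigma^s)\,ds$, and
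$$\langle m_a\rangle_\sigma=G(\theta,0)=-\int_0^\theta J(\sigma^\beta)\,d\beta .$$
The same argument gives $\langle m_r\rangle_\sigma=0$, because the symmetric current has mean zero.

Let $\tilde J(\sigma)=J(\sigma)-J(\rho_N)-J'(\rho_N)(\sigma-\rho_N)$. By (10),
$$\langle m\rangle_\sigma=-v_N\log z(\sigma)-N^{3/2}\int_0^\theta\tilde J(\sigma^\beta)\,d\beta .$$
Define $\Gamma=\langle m\rangle_{\sigma_*}$ and $V=-\partial_\sigma\langle m\rangle_\sigma|_{\sigma_*}/z'$. Since $\int_0^\theta(\sigma_*^\beta-\rho_N)\,d\beta=0$, we have
$$\sigma_*^\beta-\rho_N=\chi_N(\beta-\theta/2)+O(\theta^2)$$
for $\beta$ between $0$ and $\theta$. Also $\partial_\sigma\sigma^\beta=1+O(\theta)$. So at $\sigma_*$ the integral of $\tilde J$ equals $J''(\rho_N)\chi_N^2\theta^3/24+O(\theta^4)$, and its $\sigma$-derivative is $O(\theta^3)$. This proves item 1.

*Step 2: the decomposition.* Put $b_0=\omega-\langle\omega\rangle_{\sigma_*}$ and define $q_0$ by
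$$m=\Gamma-V(\zeta_1-1)+N^2\theta(\zeta_1\tau_1b_0-b_0)+N^2\theta^2q_0.\tag{12}$$
The mean $\langle\zeta_1\tau_1b_0-b_0\rangle_\sigma=(z(\sigma)-1)\langle b_0\rangle_\sigma$ has a double zero at $\sigma_*$. By the choice of $\Gamma$ and $V$, so does $\langle q_0\rangle_\sigma$.

As in [Y5], we move all local functions to one side of the weight. Choose $n_0$ so that $b_0$ and $q_0$ depend only on sites in $(-n_0,n_0]$, and set
$$b=\zeta_1\cdots\zeta_{n_0}\tau_{n_0}b_0,\qquad q=\zeta_1\cdots\zeta_{n_0}\tau_{n_0}q_0.$$
Then $Z_{x+n_0}\tau_{x+n_0}q_0=Z_x\tau_xq$ and $\hat q(\sigma)=z(\sigma)^{n_0}\langle q_0\rangle_\sigma$, and likewise for $b$. Summation by parts in (12) gives (11). Moreover $\hat b(\sigma_*)=0$, and $\hat q$ has a double zero at $\sigma_*$.

*Step 3: leading order.* Take the $\nu_\sigma$-covariance of (A2) with $\sum_{-n\le i\le y}\eta_i$, for large $n$. By (A1), this gives
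$$\operatorname{Cov}_\sigma(\omega,\eta_y)=\sigma(1-\sigma)\sum_k(k-|y|)_+\hat r_k(\sigma).$$
Summing over $y$ shows $\hat\omega'=D$, which proves item 2. Taking $y=0$ shows $\operatorname{Cov}_\sigma(\omega,\eta_0)=\frac12(\hat r_++\hat r_-)$.

Expanding (12) in $\theta$, using (A2) and item 1, we get
$$q_0=\tfrac12(r_++r_-)-(\eta_1-\rho_N)\big(\tau_1\omega-\hat\omega(\rho_N)\big)-\frac{a_+-a_--J(\rho_N)-J'(\rho_N)(\eta_1-\rho_N)}\lambda+O(\theta).$$
So $q$ is bounded, and up to a polynomial of bounded degree with $O(\theta)$ coefficients, $\hat q(\sigma)$ equals
$$-(\sigma-\rho_N)\big(\hat\omega(\sigma)-\hat\omega(\rho_N)\big)-\lambda^{-1}\tilde J(\sigma)=-(\sigma-\rho_N)^2\Psi_\lambda(\sigma).$$
The two polynomials have double zeros at $\sigma_*$ and $\rho_N$ respectively, and their second derivatives differ by $O(\theta)$. Taylor's formula with integral remainder gives item 3. ∎

## 6. The drift of a soft maximum

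Fix $\lambda_1\ge1$ such that $\Psi_\lambda\ge\frac12\min D$ whenever $|\lambda|\ge\lambda_1$. In this section assume
$$\lambda_1\le|\lambda|\le N^{1/4},\qquad\|\phi'\|_\infty,\|\phi''\|_\infty\le|\lambda|.$$
Take $\varphi=e^{-\lambda\phi}$ and define
$$F=X_t(\varphi),\qquad w_x=\frac{\varphi_xZ_x}F,\qquad W=\max_xw_x,\qquad U=\frac{(\partial_t+\mathcal L)F}F .$$
The quantities $w$, $W$ and $U$ depend only on $(t,\eta)$. The weights $w_x$ have average 1, so $1\le W\le N$. All bounds below are uniform in $t$.

**Lemma 7.** For $k\ge16|\lambda|$,
$$\mu(W>k)\le Cke^{-ck/\lambda^2}.\tag{13}$$
If $\mu[u^2]=1$ and $Q=\lambda^8(1+I(u))$, then $\mu[u^2W^p]\le C_pQ^{p/3}$ for $0<p<3$.

*Proof.* We may assume $k<N$. Let $\ell=\lceil eN/k\rceil\le4N/k$, and suppose $w_x=W>k$. Fewer than $\ell$ sites have weight at least $W/e$, so $w_{x+j}<W/e$ for some $1\le j\le\ell$. Hence
$$2\log w_x-\log w_{x+j}-\log w_{x-j}\ge1.$$
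The function $\phi$ contributes at most $\lambda^2(\ell/N)^2\le1/2$ to the left side. So the particle numbers in $(x-j,x]$ and $(x,x+j]$ differ by at least $\sqrt N/(2|\lambda|)$.

Cover $\mathbb T_N$ by the intervals $B=(i\ell,i\ell+3\ell]$, $0\le i<N/\ell$. There are at most $k$ of them, and they have bounded overlap. Let $E_B$ be the event that $B$ contains two adjacent intervals of equal length whose particle numbers differ by at least $\sqrt N/(2|\lambda|)$. Then $\{W>k\}\subset\bigcup_BE_B$. By (4), $\mu_B(E_B)\le4e^{-2\beta}$ with $\beta=ck/\lambda^2$. This proves (13).

Apply (3) with $X=\beta1_{E_B}$ and sum over $B$:
$$\mu[u^21_{W>k}]\le\frac C\beta\big(k^{-2}I(u)+ke^{-\beta}\big)\le CQk^{-3}.$$
The bound $CQk^{-3}$ holds trivially for $k<16|\lambda|$. Integrating this tail bound gives the moment estimate. ∎

**Proposition 8.** If $\mu[u^2]=1$, then $\mu[u^2U]\le C\lambda^6(1+I(u))^{7/15}$.

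The point of this estimate is that the exponent $7/15$ is below $1/2$.

*Proof.* We have $|\varphi'|\le\lambda^2\varphi$, $|\varphi''|\le2\lambda^4\varphi$ and $\varphi_{x+1}/\varphi_x=1+O(\lambda^2/N)$. By item 1 of Lemma 6, the first term of (11) is at most $C\lambda^4F$. The second term equals $\lambda^2F\sum_xw_x\tau_x\tilde g^x$, where
$$\tilde g^x=\frac{\varphi_{x+n_0}}{\varphi_x}\,q-\frac{\theta\varphi^\nabla_{x+n_0}}{\lambda^2\varphi_x}\,b .$$
By items 2 and 3,
$$\nu_\sigma(\tilde g^x)\le-c(\sigma-\sigma_*)^2+C|\theta||\sigma-\sigma_*|\le-\tfrac c2(\sigma-\sigma_*)^2+C_2\theta^2 .$$
So the functions $g^x=\tilde g^x-C_2\theta^2$ are admissible with uniform constants, and
$$U\le C\lambda^4+\lambda^2\sum_xw_x\tau_xg^x.\tag{14}$$

We apply Lemma 5 at a scale that depends on the weight. Choose uniformly Lipschitz functions $\psi_k$, $k\ge0$, with $\sum_k\psi_k^2=1$, such that $\psi_0$ is supported in $(-\infty,1]$ and $\psi_k$ in $[k-1,k+1]$ for $k\ge1$. Put
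$$u_{x,k}=u\sqrt{w_x}\,\psi_k(\log w_x),\qquad\text{so that}\qquad\sum_ku_{x,k}^2=u^2w_x .$$
An exchange across a bond $(y,y+1)$ with $y\ne x$ leaves $Z_x$ unchanged and changes $\log F$ by at most $C|\theta|w_y/N$. The function $s\mapsto e^{s/2}\psi_k(s)$ has supremum and Lipschitz constant at most $Ce^{k/2}$. Therefore, for $y\ne x$,
$$\mathcal D_y(u_{x,k})\le Ce^kd_y,\qquad d_y=\mathcal D_y(u)+\lambda^2N^{-3}\mu[u^2w_y^2].$$
Since $N^{-1}\sum_yw_y^2\le W$, Lemma 7 gives
$$N^2\sum_yd_y\le I(u)+\lambda^2\mu[u^2W]\le CQ.$$

Let $0<a\le1$ and $L_k=aNe^{-3k/5}$. Apply Lemma 5, translated by $x$, to $u_{x,k}$ and $g^x$ with $L=L_k$. Only the bonds $y=x+j$ with $1\le j<N$ occur. Summing over $x$ and $k$,
$$\mu\Big[u^2\sum_xw_x\tau_xg^x\Big]\le\frac C{aN}\sum_{x,k}e^{3k/5}\mu[u_{x,k}^2]+C\sum_ke^kL_k^2\sum_yd_y\le\frac Ca\mu[u^2W^{3/5}]+Ca^2Q .$$
By Lemma 7, $\mu[u^2W^{3/5}]\le CQ^{1/5}$. The choice $a=Q^{-4/15}$ bounds the right side by $CQ^{7/15}$. Inserting this in (14) finishes the proof. ∎

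## 7. Proof of Theorem 3

Set $M=2t^{-\kappa}$. For either choice of sign, put
$$m_s=\max_x\ \pm\Big(h_s(x)+NJ(\rho_N)s-\phi\Big(\frac{x-v_Ns}N\Big)\Big).$$

**One time step.** Let $N^{-7}\le\delta\le s\le t$. We claim that, if $t_0$ is small,
$$P\Big(T_M>s,\ m_{s+\delta}>m_s+\delta^\kappa\big(1+6\log\tfrac1\delta\big)\Big)\le2\delta^4.\tag{15}$$
Apply Section 6 with $\lambda=\pm\delta^{-\kappa}$; its hypotheses hold. Since $e^{|\lambda|m_s}=F_sW_s\ge F_s$, the bound on $m_{s+\delta}$ can fail only if one of the following events occurs:
$$E_1=\Big\{F_{s+\delta}\,e^{-\int_s^{s+\delta}U}>\delta^{-4}F_s\Big\},\qquad E_2=\Big\{\int_s^{s+\delta}U>1\Big\},\qquad E_3=\{W_{s+\delta}>\delta^{-2}\}.$$

The process $Fe^{-\int U}$ is a positive local martingale, so $P(E_1)\le\delta^4$.

Let $\beta=\delta^{-1-3\kappa}$. By (6) and Proposition 8,
$$\log P_\mu(E_2)\le-\beta+\delta\sup_{I\ge0}\big\{C\beta\lambda^6(1+I)^{7/15}-c_*I\big\}\le-\beta+C\delta(\beta\lambda^6)^{15/8}.$$
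The last term equals $C\beta\delta^{(1-111\kappa)/8}$, which is at most $\beta/2$ for small $t_0$. By (13),
$$P_\mu(E_3)\le C\delta^{-2}\exp(-c\delta^{-2+2\kappa}).$$

The events $E_2$ and $E_3$ depend only on the configurations from time $s$ on. Since $M^2/s\le4\delta^{-1-2\kappa}$, Theorem 2 and the Markov property give
$$P(T_M>s,\ E_2\cup E_3)\le\exp(C\delta^{-1-2\kappa})\,P_\mu(E_2\cup E_3)\le\delta^4$$
for small $t_0$. This proves (15).

**Chaining.** Let $\delta_i=2^{-i}t$, and choose $n$ with $N^{-7}\le\delta_n<2N^{-7}$. Apply (15), with both signs, to all intervals $[j\delta_i,(j+1)\delta_i]$ with $1\le i\le n$ and $1\le j<2^i$. The exceptional events have total probability at most $4\sum_{i\geq 1}2^i\delta_i^4\le t^4$.

The total jump rate is $O(N^3)$. So, outside a further event of probability $O(N^{-1})$, each dyadic interval of length $\delta_n$ contains at most one jump. On each such interval $m$ then varies by at most $2N^{-1/2}$.

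Work outside these events. Let $s\le t\wedge T_M$, and let $s'$ be the largest multiple of $\delta_n$ not exceeding $s$. If $s'>\delta_n$, partition $[\delta_n,s']$ into dyadic intervals, with at most two of each length. Their left endpoints are positive and smaller than $T_M$, so the increment bound in (15) applies to each of them. In all cases,
$$m_s\le m_0+4N^{-1/2}+2\sum_{i\ge1}\delta_i^\kappa\big(1+6\log\tfrac1{\delta_i}\big)\le m_0+\tfrac12t^{\kappa/2}$$
for small $t_0$ and large $N$. Linear interpolation adds an error of at most $\|\phi''\|_\infty N^{-2}$. So the inequality of Theorem 3 holds for all $s\le t\wedge T_M$.

In particular, the oscillation of $h$ at time $t\wedge T_M$ is at most $t^{-\kappa}+4<M$. Hence $T_M>t$, and the theorem follows. ∎

## 8. Tightness

Let $P$ be the law of the process in Theorem 1. Given $a\in(0,1)$, choose a smooth $\phi$ with $\|H_0-\phi\|_\infty<a$. By Theorem 3, for all small $t$ and all large $N$,
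$$P\Big(\sup_{s\le t}\|H^N_s-H_0\|_\infty\le3a,\ \ T_{2t^{-\kappa}}>t\Big)\ge1-t^2.\tag{16}$$
By Theorem 2, every event $E$ determined by $(\eta(s))_{s\ge t}$ therefore satisfies
$$P(E)\le t^2+C_tP_\mu(E),\tag{17}$$
with $C_t$ independent of $N$. All space and time increments of $H^N$ after time $t$ are determined by $(\eta(s))_{s\ge t}$.

We first work under $P_\mu$. By (4) and Kolmogorov's criterion, the $C^{1/3}$ seminorm of $H^N_s$ has moments of all orders bounded uniformly in $N$ and $s$. So for small $\delta$ it is at most $\delta^{-\kappa/12}$ with probability at least $1-\delta^2$.

On that event, mollifying $H^N_s$ at scale $\delta^{\kappa/2}$ gives a function $\phi$ with
$$\|H^N_s-\phi\|_\infty\le\delta^{\kappa/12},\qquad\|\phi'\|_\infty+\|\phi''\|_\infty\le C\delta^{-11\kappa/12}\le\delta^{-\kappa}.$$
Apply the Markov property and Theorem 3, with a translate of $\phi$, at each time $s=j\delta\le T$. This gives
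$$\limsup_{N\to\infty}P_\mu\Big(\max_{j\le T/\delta}\ \sup_{0\le s\le\delta}\|H^N_{j\delta+s}-H^N_{j\delta}\|_\infty>3\delta^{\kappa/12}\Big)\le C_T\delta .$$

Now use (16) on $[0,t]$ and (17) on $[t,T]$. Letting $N\to\infty$, then $\delta\to0$, then $t\to0$, we obtain for every $\varepsilon>0$
$$\lim_{\delta\to0}\limsup_{N\to\infty}P\Big(\sup_{s,s'\le T,\ |s-s'|\le\delta}\|H^N_s-H^N_{s'}\|_\infty>\varepsilon\Big)=0 .$$
In particular, $\sup_{s\le T}\|H^N_s\|_\infty$ is tight. By (17), the $C^{1/3}$ seminorm of $H^N_s$ is tight for each $s>0$, so every time marginal is tight in $C(\mathbb T)$. Hence $H^N$ is tight in $\mathbb D([0,T];C(\mathbb T))$ with continuous limit points, under both $P$ and $P_\mu$.

## 9. Identification of the limit

From now on $\lambda=\lambda_0$, so $\sigma_*=\rho_N+O(N^{-1/2})$. We need a weighted form of the second-order Boltzmann–Gibbs principle of [GJ].

**Lemma 9.** Let $g=g^N$ be uniformly bounded functions of $\eta_1,\dots,\eta_{\ell_0}$, with $\ell_0$ fixed, such that
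$$\hat g(\sigma_*)=o(N^{-1}),\qquad\hat g'(\sigma_*)=o(N^{-1/2}),\qquad\hat g''(\sigma_*)=o(1).$$
Let $\psi^N_x(s)$ be deterministic and uniformly bounded, let $p\in\{1,2\}$, and let $s_0>0$. Then, in $P$-probability,
$$\sup_{s_0\le t\le T}\Big|\int_{s_0}^t\sum_x\psi^N_xZ_x^p\,\tau_xg\,ds\Big|\to0 .$$

*Proof.* After division by $Z_0(s_0)^p$, the integral depends only on $(\eta(s))_{s\ge s_0}$. The variable $\log Z_0(s_0)$ is tight under both $P$ and $P_\mu$. By (17), it suffices to prove the claim under $P_\mu$.

To make the weights bounded and the process stationary, fix a large $\Lambda_0$ and choose $\Lambda\in N^{-1/2}\mathbb Z\cap[\Lambda_0,\Lambda_0+1]$. Consider the finite chain $(\eta,\,h(0)\bmod\Lambda)$ with $h(0)\in N^{-1/2}\mathbb Z$. Its uniform measure $\bar\mu$ is invariant, because the total rates into and out of a state are those of $\eta$. Define $\mathcal D_B$ and $I$ for this chain as before.

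Replace $Z_x^p$ by $G_x=G(h_s(x)+NJ(\rho_N)s)$, where $G$ is $\Lambda$-periodic and $G(y)=e^{p\lambda_0y}$ on $[-\Lambda/2,\Lambda/2)$. We show that the modified supremum tends to zero in $L^2$ for the stationary chain. Constants may now depend on $\Lambda_0$ and $T$.

By (4), $\|\sigma_\ell-\sigma_*\|_{L^6(\mu)}\le C\ell^{-1/2}$ for $\ell\le N$. So (5) and Taylor's formula give
$$\|g_\ell\|_2\le C/\ell\quad(\ell_0\le\ell\le N),\qquad N\|g_L\|_2\to0\quad\text{if }L\asymp N.\tag{18}$$

Let $2\ell\le N/2$. Exchanges within $B=x+[1,2\ell]$ leave $G_x$ unchanged, and $\tau_x(g_\ell-g_{2\ell})$ has mean zero under averaging over these exchanges. The Poincaré inequality and (18) give
$$|\bar\mu[u\,G_x\tau_x(g_\ell-g_{2\ell})]|\le C\mathcal D_B(u)^{1/2}.$$
By Cauchy–Schwarz,
$$\Big|\bar\mu\Big[u\sum_x\psi^N_xG_x\tau_x(g_\ell-g_{2\ell})\Big]\Big|\le C(\ell/N)^{1/2}I(u)^{1/2}.$$
The same bound holds for $g-g_{\ell_0}$, with $\ell=\ell_0$.

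Fix a small $a>0$ and take $L=2^n\ell_0\in[aN/2,aN]$. Write $g-g_L$ as a telescoping sum and apply (7) to each term. Bound the term containing $g_L$ by the triangle inequality and (18). The modified supremum then has $L^2$ norm at most $C\sqrt a+o(1)$. Since $a$ is arbitrary, it tends to zero.

This convergence persists after conditioning on $h_0(0)\in[0,1]$, an event of probability at least $1/\Lambda$. The conditioned process is the $P_\mu$-process shifted vertically by an independent number in $[0,1]$. If the unshifted process satisfies $\sup_s\|H^N_s\|_\infty<\Lambda/2-1$, the modified and original integrals differ by a factor between $e^{-2|\lambda_0|}$ and $e^{2|\lambda_0|}$. Letting $\Lambda_0\to\infty$ and using tightness completes the proof. ∎

**The drift.** Fix $\varphi\in C^\infty(\mathbb T)$ and consider (11). By item 1 of Lemma 6,
$$\Gamma\to\gamma:=\tfrac1{12}D_0\chi^2\lambda_0^4,\qquad N^{-1}(V\varphi^\nabla_x-v_N\varphi'_x)=O(N^{-1/2}).$$
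By the choice of $\lambda_0$,
$$\Psi_{\lambda_0}(\sigma_*)\to D_0+\frac{J''(\rho)}{2\lambda_0}=0 .$$
So $q$ satisfies the hypotheses of Lemma 9.

Write $\theta b=D_0(\zeta_1-1)+g$. By item 2 of Lemma 6 and $z(\sigma_*)=1$, this $g$ also satisfies those hypotheses. The remaining term is
$$-D_0\sum_x\varphi^\nabla_{x+n_0}(Z_{x+1}-Z_x)=\frac{D_0}N\sum_x\big(\varphi''_x+O(N^{-1})\big)Z_x .$$

Let $\mathcal M^N$ be the Dynkin martingale of $X_t(\varphi)$. We have shown that, in probability and uniformly in $t\in[s_0,T]$,
$$X_t(\varphi)-X_{s_0}(\varphi)-\int_{s_0}^tX_s(D_0\varphi''+\gamma\varphi)\,ds-(\mathcal M^N_t-\mathcal M^N_{s_0})\to0.\tag{19}$$

**The bracket.** A jump between $x$ and $x+k$ changes $X_t(\varphi)$ by $\pm N^{-1}\theta kZ_x(\varphi_x+O(N^{-1/2}))$. Therefore
$$\frac d{dt}\langle\mathcal M^N\rangle_t=\frac{\lambda_0^2}N\sum_xZ_x^2\big(\varphi_x^2\,\tau_xf+O(N^{-1/2})\big),\qquad f=\sum_kk^2r_k(\eta_0-\eta_k)^2,$$
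and $\hat f(\rho)=2\chi D_0$. Shifting $f$ by a fixed number $n$ of sites affects only the error term. Choose $n$ so that $\tau_nf$ depends only on positive sites. Lemma 9 with $p=2$ and $g=N^{-1}(\tau_nf-2\chi D_0)$ gives, in the same sense as (19),
$$\langle\mathcal M^N\rangle_t-\langle\mathcal M^N\rangle_{s_0}-2\chi D_0\lambda_0^2\int_{s_0}^t\frac1N\sum_x\varphi_x^2Z_x^2\,ds\to0.\tag{20}$$

**Conclusion.** Let $H$ be a subsequential limit of $H^N$. It is continuous and starts from $H_0$. Stop the processes when $\|H^N_t\|_\infty$ first reaches a large level $K$. For all but countably many $K$, these stopping times converge jointly with $H^N$. The stopped martingales have bounded brackets and jumps, hence bounded fourth moments. So the martingale property of $\mathcal M^N$ and of $(\mathcal M^N)^2-\langle\mathcal M^N\rangle$ passes to the limit.

Use (19) and (20), then let $s_0\downarrow0$ and $K\uparrow\infty$. For $\mathcal Z_t=e^{\lambda_0H_t-\gamma t}$ and every smooth $\varphi$, we find that
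$$\int_{\mathbb T}\varphi\,\mathcal Z_t-\int_{\mathbb T}\varphi\,e^{\lambda_0H_0}-D_0\int_0^t\!\!\int_{\mathbb T}\varphi''\mathcal Z_s\,ds$$
is a continuous local martingale with bracket $2\chi D_0\lambda_0^2\int_0^t\int_{\mathbb T}\varphi^2\mathcal Z_s^2\,ds$.

This is the martingale problem for (1), and it determines the law of $\mathcal Z$ (see [BG, W]). Indeed, dividing the associated martingale measure by $\lambda_0\sqrt{2\chi D_0}\,\mathcal Z$ produces a white noise for which $\mathcal Z$ solves (1), and continuous solutions of (1) on $\mathbb T$ are pathwise unique. Thus every limit point has the law of $\lambda_0^{-1}(\log\mathcal Z_t+\gamma t)$. This proves Theorem 1. ∎
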